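# The scaling limit of the chemical distance in the critical planar Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the graph distance on the spin clusters of the critical Ising model on $\mathbb Z^2$ converges, after rescaling, to the geodesic CLE$_3$ carpet metric of Miller and Tian. This proves their scaling limit conjecture for the Ising model. We deduce that the chemical distance exponent exists, and we show that the limit is conformally covariant.

## 1. Introduction

Let $\mu$ be the critical Ising measure on $\mathbb Z^2$. For a configuration $\sigma$, let $\Upsilon(\sigma)\subset\mathbb C$ be the union of the plus sites and the nearest-neighbour edges joining them. Its components are the *clusters*. The *chemical distance* is the length of a shortest path in $\Upsilon(\sigma)$.

The cluster boundaries converge to the whole-plane nested CLE$_3$. Each CLE loop bounds a *carpet*, the closed region it encloses minus the interiors of the loops inside it. Carpets carry alternating signs. From now on "carpet" means plus carpet, and $\Upsilon$ is the union of the carpets. Miller and Tian [MT] constructed a geodesic metric $D$ on each carpet, which scales with an exponent $\theta=\theta(3)>1$. Put $D=\infty$ between different carpets.

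Let $S(z,n)$ be the chemical distance between $\partial B(z,n)$ and $\partial B(z,2n)$. Let $S^D_\lambda$ be the $D$-distance between $\partial B(0,\lambda)$ and $\partial B(0,2\lambda)$. Define
$$\mathfrak a_n=\mathbb E[S(0,n)\mid S(0,n)<\infty],$$
and fix the multiplicative constant in $D$ by $\mathbb E[S^D_1\mid S^D_1<\infty]=1$.

**Theorem A (scaling limit).** *Let $n_k\to\infty$. Couple critical Ising models on $n_k^{-1}\mathbb Z^2$ with CLE$_3$ so that the loops converge almost surely. Let $d_k$ be the chemical distance, counted in lattice steps and divided by $\mathfrak a_{n_k}$. For every carpet $X$, with $X_k$ the cluster converging to it,*
$$\{(x,y,d_k(x,y)):x,y\in X_k\}\longrightarrow\{(x,y,D(x,y)):x,y\in X\}$$
*in probability for the Hausdorff distance. In particular $(X_k,d_k)\to(X,D)$ in the Gromov–Hausdorff sense.*

**Theorem B (exponent).** *For every $\lambda>0$, $S(0,\lambda n)/\mathfrak a_n\to S^D_\lambda$ in law, and all positive moments conditional on finiteness converge. Consequently*
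$$\mathfrak a_{\lambda n}/\mathfrak a_n\to\lambda^\theta,\qquad \mathfrak a_n=n^{\theta+o(1)}.$$

**Theorem C (conformal covariance).** *Theorem A holds, with the same $\mathfrak a_n$, in every Jordan domain with minus boundary conditions. If $\varphi$ is a conformal map between Jordan domains, then almost surely every path $P$ in a carpet, parametrized by $D$-length, satisfies*
$$\operatorname{len}_D(\varphi\circ P)=\int|\varphi'(P(t))|^\theta\,dt .$$

We do not determine the value of $\theta$.

**Previous work.** Benoist and Hongler [BH] proved convergence of the Ising loops. Miller [M] proved tightness of continuum approximations to the CLE$_\kappa$ carpet metric for $\kappa\in(8/3,4)$, and Miller and Tian [MT] proved uniqueness and scale covariance. Both papers conjecture Theorem A. Conformal covariance of the continuum metric is announced in [MT] as future work.

For Ising clusters, crossing estimates and [AB] give a lower bound $n^{1+c}$ on crossing lengths. Reeves [R] proved an upper bound for the related random-cluster model. To our knowledge, neither tightness nor the existence of an exponent was known for Ising clusters.

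The closest result is due to Đanković, Markering, Miller and Yuan [DMMY], who proved convergence of the chemical distance for critical site percolation on the triangular lattice. That work concerns an independent model and rests on the theory of metrics on non-simple CLE gaskets.

**Method.** The main step is a rigidity theorem: a subsequential limit dominated by a multiple of $D$ is itself a multiple of $D$. Comparing optimal Lipschitz constants and forcing geodesics through shortcuts are ideas from [GM, DG, MT]. We carry this out with a single local modification and a first-moment count, in the spirit of van den Berg and Kesten [BK]. The argument allows the limit to be degenerate, and does not require it to be determined by the CLE. For this reason it also gives the missing nondegeneracy estimate, when applied at the scales where the ratio of large to small distances is greatest.

## 2. Inputs

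We write $A(z;r,r')$ for an open annulus. Sites are *$*$-adjacent* if they share a face. A plus path cannot cross a minus $*$-path. A *continuum* is a compact connected set. For a length metric $\varrho$, we write $\varrho(x,y;U)$ for the infimum of the lengths of paths from $x$ to $y$ in $U$. Probability spaces are complete.

### 2.1 Crossings and mixing

By [DHN, Theorem 1], critical FK-Ising crossing probabilities of rectangles of fixed shape are bounded away from $0$ and $1$, uniformly in the scale and the boundary conditions. The Edwards–Sokal coupling and the FKG inequality then give uniform lower bounds under $\mu$ for plus or minus crossings and circuits of any fixed shape. We call these bounds RSW.

**Lemma 1.** *Let $K$ be a compact subset of a bounded open set $U$. There is $C$ such that, for all $z$ and $r\ge1$, the conditional law of the spins in $z+rK$ given those outside $z+rU$ has density in $[C^{-1},C]$ with respect to their unconditional law. For $K=\bar B(0,1)$ and $U=B(0,R)$, one can take $C\to1$ as $R\to\infty$.*

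*Proof.* Bounded $r$ is covered by finite energy. For large $r$, let $Z(\eta,\xi)$ be the partition function of the intermediate region with inner spins $\eta$ and outer spins $\xi$. The FKG lattice condition is preserved when spins are summed out, so $\log Z$ is supermodular. Hence
$$1\le\frac{Z(\eta,\xi)Z(-,-)}{Z(\eta,-)Z(-,\xi)}\le\Big(\frac{Z(+,+)}{Z(+,-)}\Big)^2 .$$
The ratio $Z(+,-)/Z(+,+)$ is the wired FK probability that no open path joins the two boundaries. By [DHN] it is bounded below, and it tends to $1$ as $R\to\infty$. The conditional probability of $\eta$ is proportional to $Z(\eta,\xi)$ times a function of $\eta$ alone, so the lemma follows. ∎

Thus RSW also holds conditionally on the spins outside a fixed-shape neighbourhood of the crossing.

### 2.2 Convergence of loops

The theorem of [BH] says that, in a Jordan domain with monochromatic boundary conditions, the oriented cluster boundaries converge in law to nested CLE$_3$. Convergence means that loops can be matched one-to-one so that matched loops are uniformly close up to reparametrization and unmatched loops are small. By Lemma 1, the same holds locally under $\mu$, with limit the whole-plane CLE$_3$ of [KW].

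The limiting loops are simple, disjoint and locally finite, and every bounded set is surrounded by one. So the carpets are disjoint compact sets, and only finitely many of diameter at least $\varepsilon$ meet a bounded set. By Sierpiński's theorem, a continuum in $\Upsilon$ lies in one carpet. When the loops converge, we have:

* **(C1)** Each carpet $X$ is the Hausdorff limit of a cluster $X_k$. These eventually include all clusters of diameter at least $\varepsilon$ meeting a given bounded set.
* **(C2)** If $x_k,y_k\in X_k$ and $|x_k-y_k|\to0$, they are joined in $X_k$ by a path whose diameter tends to $0$.
* **(C3)** Every path in $X$ is a uniform limit of paths in $X_k$.

For (C1), nesting relations between macroscopic loops are eventually preserved, and the boundary loops of $X$ are dense in $X$. If (C2) failed near a point $x$, two edge-disjoint interface arcs with ends on a fixed circle about $x$ would pass within $o(1)$ of $x$. In the limit, two loops would meet at $x$ or one loop would visit $x$ twice, which is impossible. Finally, (C3) follows from (C1) and (C2) by subdividing the path.

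### 2.3 The continuum metric

We use only the following qualitative results of [MT, §§1.3, 2.6, 2.7].

* **(D1)** On each carpet $X$, $D$ is a geodesic metric inducing the Euclidean topology. There are deterministic $\varepsilon_j\to0$ and $c_j>0$ such that
$$c_j\inf_{P\subset X,\ P:x\to y}\operatorname{Leb}(B_{\varepsilon_j}(P))\longrightarrow D(x,y)$$
uniformly on $X\times X$, in probability. Here $B_\varepsilon(P)$ is the $\varepsilon$-neighbourhood of $P$.
* **(D2)** There is $\theta>1$ such that, for fixed $\lambda>0$ and $z$, almost surely $D_{\lambda X+z}(\lambda x+z,\lambda y+z)=\lambda^\theta D_X(x,y)$.
* **(D3)** There are deterministic $\alpha,\chi>0$ such that on each bounded set, for a random $C<\infty$, we have $C^{-1}|x-y|^\chi\le D(x,y)\le C|x-y|^\alpha$ whenever $x,y$ lie in the same carpet.

Passing to a subsequence, we assume that the convergence in (D1) is almost sure for all carpets and their rational dilates.

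**Lemma 2.** *Let $\Upsilon,\Upsilon'$ be two realizations for which (D1) holds, and let $U$ be open with $\Upsilon\cap U\subset\Upsilon'$. Then the length in $\Upsilon'$ of any path in $\Upsilon\cap U$ is at most its length in $\Upsilon$.*

*Proof.* If $x,y$ are close enough on the path, then $D(x,y)<D(x,\Upsilon\setminus U)$. By uniform convergence, near-minimizers in (D1) eventually stay in $U$, so they lie in $\Upsilon'$. Thus $D'(x,y)\le D(x,y)$. Sum over fine partitions. ∎

In particular, lengths in $U$ are determined by $\Upsilon\cap U$.

### 2.4 Limit configurations

Let $\mathcal K$ be the space of planar continua. Let $\Omega$ be the space of closed subsets of $\mathcal K\times[0,\infty]$ with Kuratowski convergence; it is compact and metrizable. Given a configuration $\sigma$ on $\delta\mathbb Z^2$ and a unit for chemical length, define
$$\omega(\sigma)=\{(K,t):K\subset\Upsilon(\sigma)\text{ is a continuum of total length at most }t\}\in\Omega .$$
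The restriction of $\omega$ to an open set $U$ keeps the pairs with $K\subset U$. It depends continuously on $\omega$.

We will consider sequences $\sigma_k$ with mesh tending to $0$ and laws at most $C\mu$. By passing to subsequences and using Skorokhod's theorem, we always assume that the loops, the sets $\omega(\sigma_k)$, and any countable family of auxiliary $[0,\infty]$-valued variables converge almost surely.

The limit $\omega$ determines $\Upsilon$, as the union of its nondegenerate continua. The law of $\Upsilon$ is absolutely continuous with respect to the CLE law, so $D$ is defined. By (C3), inclusions $\Upsilon(\sigma_k)\cap U\subset\Upsilon(\sigma'_k)$ pass to the limit for open $U$.

Under $\mu$, Lemma 1 gives the following property for $r\ge\delta$. It passes to weak limits, where it holds for all $r>0$.

* **(M)** The joint law of the restrictions to $B(z,10r)$ and to $\mathbb C\setminus\bar B(z,30r)$ lies between $C_0^{-1}$ and $C_0$ times the product of its marginals.

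## 3. Local costs

For a continuum $K$, put
$$\mathcal A_r(K)=\{z\in r\mathbb Z^2:\operatorname{dist}(z,K)<r\}.$$
This set is $*$-connected and has at least $c\operatorname{diam}(K)/r$ points. The next lemma is a version of the greedy lattice animal bound of [CGGK].

**Lemma 3.** *Let $Y_z\ge0$, $z\in r\mathbb Z^2$, satisfy $\mathbb EY_z^4\le1$. Suppose that for any $m$ points at mutual distance at least $40r$, the joint law is at most $C_0^m$ times the product law. There is $C_1=C_1(C_0)$ such that, for fixed $\varepsilon,R_0>0$, with probability tending to $1$ as $r\to0$,*
$$\sum_{z\in\mathcal A}Y_z\le C_1|\mathcal A|$$
*for all $*$-connected $\mathcal A\subset r\mathbb Z^2\cap B(0,R_0)$ with $|\mathcal A|\ge\varepsilon/r$. The rate does not depend on the family $(Y_z)$.*

*Proof.* Treat each residue class modulo $40r$ separately. By touring a spanning tree, any $m$ points of a $*$-connected set of size $N$ can be ordered so that their successive $\ell^\infty$ distances sum to at most $2Nr$. So there are at most $C_{R_0}r^{-2}(CN/m)^{2m}$ such $m$-tuples. For each, the probability that all $m$ variables exceed $2^j$ is at most $(C_02^{-4j})^m$.

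Take $m=m_j=\lceil C'N4^{-j}+\log^2(1/r)\rceil$ with $C'$ large. A union bound shows that, with probability tending to $1$, no such tuple exists for any $N$ and any $j\ge0$ with $2^j\le r^{-3/4}$. Also $\max Y_z\le r^{-3/4}$ outside an event of probability $O(r)$. The sum is then at most
$$N+\sum_j2^{j+1}m_j\le CN+Cr^{-3/4}\log^2(1/r).$$
The last term is $o(N)$. ∎

In particular, if local bad events have probability at most $p$, then at most a fraction $C_1p^{1/4}$ of each such $\mathcal A$ is bad.

Let $\varrho$ be either $D$ or a lattice chemical distance. Define:

* $L(z,r)$, the supremum of $\varrho(x,y;B(z,4r))$ over $x,y$ joined by a path in $\Upsilon\cap B(z,2r)$;
* $N(z,r)$, one plus the number of path components of $\Upsilon\cap B(z,2r)$ meeting both $B(z,r)$ and $\partial B(z,3r/2)$;
* $Y(z,r)=N(z,r)L(z,r)$.

For a continuum $K\subset\Upsilon$, at most $N(z,r)$ of the path components of $\Upsilon\cap B(z,2r)$ meet $K\cap B(z,r)$. As $z$ varies, these components give a relatively open cover of $K$. A simple chain in this cover yields
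$$\varrho(x,y;B_{5r}(K))\le\sum_{z\in\mathcal A_r(K)}Y(z,r),\qquad x,y\in K.\tag{1}$$

**Lemma 4.** *$N(z,r)$ has exponential tails, uniformly in $z$ and $r$, both under $\mu$ and in the continuum.*

*Proof.* On the lattice we may assume $r/\delta$ is large. If $j\ge2$ distinct plus clusters of $A(z;1.1r,1.4r)$ cross this annulus, then so do $j$ distinct minus $*$-clusters of the annulus. Condition on the spins outside it, and explore one at a time the minus $*$-clusters touching its inner boundary. After each exploration, the explored neighbours of unexplored sites are plus. By monotonicity and RSW, the conditional probability of a further minus crossing is at most $1-c$.

In the continuum, (C3) approximates crossings in distinct components by lattice crossings. These eventually lie in distinct clusters of the annulus, since otherwise a limiting continuum would join the components. ∎

**Lemma 5.** *Suppose that $\mathbb P(L(z,r)>tr)\le Ct^{-p}$ for some $p>0$ and all $z$, $r\le r_0$, $t\ge1$. In the lattice case, suppose also that $\delta\le1$ and that $L(z,r)\le Cr$ for $r\le\delta$. Then every moment of $L(z,1)$ is bounded, uniformly in $z$ and $\delta$.*

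*Proof.* Centre coordinates at $z$. Let $\beta=\min(\alpha,1)/4$ and $\varepsilon=\min(p,1)/8$. For large $t$, put
$$T_j=t^{(1+\varepsilon)^j},\qquad r_j=t/T_j,\qquad \lambda_j=r_j/r_{j+1}=T_j^\varepsilon .$$
The origin has level $0$. The children of a level-$j$ point are the points of $r_{j+1}\mathbb Z^2$ within distance $2r_j+r_{j+1}$ of it. There are at most $C\lambda_j^2$ of them, and all descendants of the origin lie in $B(0,3)$.

Define $L^\circ$ like $L$, but using $\varrho(\cdot,\cdot;B(0,4))$. Then $L^\circ\le L$ for these points. Call a level-$j$ point $y$ *heavy* if $L^\circ(y,r_j)>tr_j^\beta$. At sufficiently deep levels nothing is heavy, by (D3) or by the lattice hypothesis. So if $L(0,1)>t$, some heavy point, say of level $j$, has no heavy child. The chain argument for (1) gives
$$tr_j^\beta<\sum_{\text{children }y}N(y,r_{j+1})\,L^\circ(y,r_{j+1}).$$

Suppose all these $N$ are at most $\lambda_j^{\beta/2}$. Call a child *large* if $L(y,r_{j+1})>tr_j^\beta\lambda_j^{-3}$. The children that are not large contribute at most $tr_j^\beta/2$ in total. Each large child contributes at most $tr_j^\beta\lambda_j^{-\beta/2}$. So there are at least $\lambda_j^{\beta/2}/2$ large children. For any fixed $m$ and large $t$, some $m$ of them are $40r_{j+1}$-separated.

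The threshold for being large is at least $T_j^{1/2}r_{j+1}$. So a child is large with probability at most $CT_j^{-p/2}$, and is never large if $r_{j+1}\le\delta$. By (M) and Lemma 4,
$$\mathbb P(L(0,1)>t)\le\sum_j\Big[CT_j^2\big(CT_j^{2\varepsilon-p/2}\big)^m+CT_{j+1}^2e^{-c\lambda_j^{\beta/2}}\Big]\le C_mt^{2-mp/4}.$$
Since $m$ is arbitrary, the lemma follows. ∎

**Proposition 6.** *There is a constant $C$ such that, for fixed $\varepsilon,R_0>0$, the following hold with probability tending to $1$ as $r\to0$. For every continuum $K$ and every path $P$ in $\Upsilon\cap B(0,R_0)$ of diameter at least $\varepsilon$,*
$$\sup_{x,y\in K}D(x,y)\le Cr^\theta|\mathcal A_r(K)|,\qquad r^\theta|\mathcal A_r(P)|\le C\operatorname{len}_D(P).\tag{2}$$

*Proof.* Choose $\gamma>\max(1,\chi/\alpha)$. Two points joined in $B(z,2r)$ are joined by a chain of at most $Cr^{2-2\gamma}$ points of the same path, with spacings $O(r^\gamma)$. By (D3), for small $r$ the geodesics between consecutive points have length at most $1$ and diameter at most $r$. So, with probability at least $1/2$, $L(z,r)\le r^{-2\gamma}$ for all $z\in B(0,1)$.

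The lower bound in (M), applied to $cr^{-2}$ separated points, now gives $\mathbb P(L(0,r)>r^{-2\gamma})\le Cr^2$. By (D2), $L(0,1)$ has a polynomial tail and Lemma 5 applies. With Lemma 4 we obtain
$$\|Y(z,r)\|_4\le Cr^\theta\qquad\text{for the metric }D.\tag{3}$$
The first inequality in (2) follows from (1), (3) and Lemma 3.

Call $z$ *slow* if every path in $\Upsilon\cap B(z,10r)$ of diameter at least $r$ has length at least $h_0r^\theta$. By (D2) and (D3), we can choose $h_0>0$ so that Lemma 3 makes at least three quarters of the points of every $\mathcal A_r(K)$ slow. The path $P$ crosses $A(z;r,2r)$ for each $z\in\mathcal A_r(P)$, and these annuli have bounded overlap. This gives the second inequality. ∎

## 4. A provisional normalization

We first work on $\mathbb Z^2$ with unit edge lengths. Fix $p_0>0$ with $C_1p_0^{1/4}\le1/2$ and $p_0<\inf_{z,\,n\ge1}\mu(S(z,n)<\infty)$. For real $n\ge1$, define
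$$q(n)=\sup\{t:\mu(S(z,n)<t)\le p_0\text{ for all }z\},\qquad Q(n)=\sup_z\mathbb EL(z,n),$$
$$\mathfrak b_n=q(n)\sup_{1\le m\le n}\frac{Q(m)}{q(m)} .$$
These are finite, and $\mathfrak b_n\ge cq(n)\ge cn$.

**Lemma 7.** *There are $C$ and $r_0>0$ such that $q(rn)\le Crq(n)$ whenever $1/n\le r\le r_0$. Moreover, for each $r\le r_0$,*
$$\limsup_{n\to\infty}q(rn)/q(n)\le Cr^\theta .$$

*Proof.* Rescale space by $1/n$. By lattice translations, it suffices to consider crossings $\gamma\subset\bar B(0,3)$ of diameter at least $1$. Let $r_0$ be small. By Lemma 3, with probability at least $1-p_0/2$, every such $\gamma$ has the following property: for at least half of the $z\in\mathcal A_r(\gamma)$, crossing $A(z;r,2r)$ takes at least $q(rn)$ steps. Then $\gamma$ has at least $cq(rn)|\mathcal A_r(\gamma)|$ steps. Since $|\mathcal A_r(\gamma)|\ge c/r$, the first claim follows.

By (2) and (D3), with probability at least $1-p_0/4$, every continuum $K\subset\Upsilon\cap\bar B(0,3)$ of diameter at least $1$ has $|\mathcal A_r(K)|\ge cr^{-\theta}$. If $\gamma_k\to K$, then eventually $\mathcal A_r(K)\subset\mathcal A_r(\gamma_k)$. So for large $n$ the same lower bound holds for all lattice crossings with probability at least $1-p_0/2$. This proves the second claim. ∎

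It follows that $\mathbb EL(z,m)\le C(m/n)\mathfrak b_n$ for $1\le m\le r_0n$. For $m\le1$ we have $L(z,m)\le Cm\le C'(m/n)\mathfrak b_n$ deterministically. Lemmas 4 and 5 therefore give
$$\|Y(z,n)\|_p\le C_p\mathfrak b_n\qquad\text{for all }z,\ n\ge1,\ p<\infty .\tag{4}$$

Now use mesh $1/n$ and divide numbers of steps by $\mathfrak b_n$. Since $\mathfrak b_{rn}/\mathfrak b_n\le q(rn)/q(n)$, in these units
$$\limsup_{n\to\infty}\ \sup_z\|Y(z,r)\|_4\le Cr^\theta,\qquad r\le r_0.\tag{5}$$

Take a sequence $n_k\to\infty$ along which $\omega(\sigma_k)$ converges in law, and call the limit law $\mathbf P$. It is translation invariant and satisfies (M). Until Section 6, $d_k$ denotes the chemical distance in the units $\mathfrak b_{n_k}$. For $x,y\in\Upsilon$, set
$$d(x,y)=\inf\{t:(K,t)\in\omega\text{ for some }K\ni x,y\}.$$

**Lemma 8.** *Almost surely, for every carpet $X$ and all $x_k,y_k\in X_k$ converging to $x,y$, we have $d_k(x_k,y_k)\to d(x,y)$. The function $d$ is a continuous pseudometric on $X$, and $d\le CD$ for a deterministic $C$.*

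*Proof.* Include the lattice variables $L_k(z,r)$, for dyadic $r$ and $z\in r\mathbb Z^2$, in the coupling. By (5), Fatou's lemma and the summability of $r^{4\theta-2}$ over dyadic $r\le 1$, almost surely
$$\lim_{r\to0}\ \limsup_k\ \max_{z\in r\mathbb Z^2\cap B(0,R_0)}L_k(z,r)=0\quad\text{for every }R_0.\tag{6}$$
With (C2), this shows that $d_k(x_k,y_k)\to0$ if $x=y$.

In general, subsequential limits of lattice geodesics show that $d(x,y)\le\liminf d_k(x_k,y_k)$. Conversely, let $(K,t)\in\omega$ with $K$ containing distinct points $x,y$. Its approximating continua eventually lie in $X_k$, and they can be joined to $x_k$ and $y_k$ at cost $o(1)$. This proves convergence, and hence the triangle inequality for $d$.

Let $P$ be a $D$-geodesic from $x$ to $y$, and approximate it by lattice paths $\gamma_k$. Eventually $|\mathcal A_r(\gamma_k)|\le25|\mathcal A_r(P)|$. By (5), with probability tending to $1$ as $r\to0$, the conclusion of Lemma 3 holds for the lattice variables $Y(z,r)/(Cr^\theta)$ for infinitely many $k$. Then (1) and (2) give
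$$d(x,y)\le Cr^\theta|\mathcal A_r(P)|\le C'D(x,y),$$
simultaneously for all $P\subset B(0,R_0)$ of diameter at least $\varepsilon$. The constant does not depend on $\varepsilon$ or $R_0$. Thus $d\le C'D$, which also gives continuity. ∎

## 5. Rigidity

**Theorem 9.** *There is a deterministic $c\ge0$ such that $d=cD$, $\mathbf P$-almost surely.*

Let $0\le M_-\le M_+<\infty$ be the optimal deterministic constants for which $M_-D\le d\le M_+D$ almost surely on all carpets. Suppose for a contradiction that $M_-<M_+$, and put $M=(M_-+M_+)/2$.

### 5.1 Shortcuts exist

A *shortcut at $(z,r)$* consists of a pair $(K,t)\in\omega$ and points $u,v\in K$ such that
$$K\subset B(z,3r),\qquad |u-v|=\operatorname{diam}K\ge r,\qquad t\le M\,D(u,v;B(z,10r)).$$
Its existence depends only on the restriction to $B(z,10r)$, and has a probability independent of $z$.

**Lemma 10.** *There are $p>0$ and arbitrarily small $r$ for which a shortcut at $(0,r)$ has probability at least $p$.*

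*Proof.* Suppose instead that the probability tends to $0$. Take $x,y$ in one carpet contained in $B(0,R_0)$, with $|x-y|\ge\varepsilon$. Take lattice geodesics $\gamma_k$ between approximations of $x$ and $y$, converging along a subsequence to a continuum $K$.

By Lemma 3, with probability tending to $1$ as $r\to0$, for all such $K$ at least half of the points of $\mathcal A_r(K)$ are slow and have no shortcut. By (2), we can choose at least $cr^{-\theta}D(x,y)$ of these points that are $5r$-separated.

For each chosen $z$, take a subpath of $\gamma_k$ from $B(z,r)$ to its next visit to $\partial B(z,2r)$. Within it, take the subpath between two points realizing its diameter. These subpaths are disjoint. Along a subsequence their order along $\gamma_k$ is constant, and their ranges, endpoints and lengths converge. Call the limiting endpoints $u_i,v_i$ and the limiting lengths $t_i$.

Since there is no shortcut, $t_i\ge MD(u_i,v_i)$. Since $z$ is slow, $D(u_i,v_i)\ge h_0r^\theta$. Using $d\ge M_-D$ on the gaps between the subpaths, we get
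$$d(x,y)\ge M_-D(x,y)+(M-M_-)\sum_iD(u_i,v_i)\ge(M_-+c')D(x,y).$$
Here $c'>0$ does not depend on $\varepsilon$ or $R_0$. This contradicts the optimality of $M_-$. ∎

Fix this $p$ and consider only such $r$. We next construct a modification near a point $z$ that forces a passing geodesic through a shortcut. In §§5.2–5.4 we put $z$ at the origin, and use $r$ as the Euclidean unit and $r^\theta$ as the unit of length. No constant will depend on $z$ or $r$.

### 5.2 Constants and geometry

Call $\Upsilon$ *$(\varepsilon,\eta)$-regular at scale $\lambda$* if the following holds. Whenever $x,y\in B(0,4\lambda)$ satisfy $|x-y|\le\eta\lambda$, and each lies on a path in $\Upsilon$ of diameter at least $\varepsilon\lambda$, we have
$$D(x,y;B(0,5\lambda))\le\varepsilon\lambda^\theta .$$
For $\varepsilon<1$ this event is determined in $B(0,5\lambda)$. Its probability does not depend on $\lambda$. It tends to $1$ as $\eta\to0$, by (D3) and because the carpets are disjoint and locally finite.

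Choose $p'>0$ with $C_1p'^{1/4}\le p/4$. Let $\hat\Upsilon$ and $\Upsilon^0$ each have the CLE law. Choose $h,s,\ell_0,\eta,\rho$, in this order, so that each of the following events has probability at least $1-p'/6$. By scaling, the choices do not depend on $R$.

* **(G1)** Every path in $\hat\Upsilon\cap B(0,10)$ of diameter at least $1$ has length at least $h$, and every crossing of $A(0;R/2,R)$ in $\Upsilon^0$ has length at least $hR^\theta$. Here $0<h<1$. Put $g=(M_+-M)h/2$ and $\varepsilon=\min\{1/4,\ g/(2M_++4)\}$.
* **(G2)** $\hat\Upsilon$ is $(\varepsilon,s)$-regular at scale $1$, where $0<s<1/4$.
* **(G3)** Any two points of any continuum $K\subset\hat\Upsilon\cap B(0,3)$ are joined in $\hat\Upsilon\cap B_{s/10}(K)$ by a path of length at most $\ell_0$. Such an $\ell_0$ exists by (1).
* **(G4)** $\Upsilon^0$ is $(h/10,\eta)$-regular at scale $R$, where $0<\eta<1$.
* **(G5)** $\Upsilon^0$ is $(\varepsilon_1,2\rho)$-regular at scale $R$, where $\varepsilon_1=\min(h/10,\eta/2)$ and $0<\rho\le\eta/4$.

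Now fix $R$ so large that
$$\rho R>20,\qquad hR^\theta/2>\ell_0+1.\tag{7}$$

Consider the compact set of quadruples $(a,b,u,v)$ with
$$a,b\in\partial B(0,R),\quad|a-b|\ge\eta R,\qquad u,v\in\bar B(0,3),\quad|u-v|\ge1 .$$
Let $\Lambda$ be the closed $s/10$-neighbourhood of the lens $\bar B(u,|u-v|)\cap\bar B(v,|u-v|)$. A set whose diameter is realized by $u,v$ lies in this lens.

A *pattern* consists of the following objects.

* A closed polygonal Jordan region $\mathcal R$, whose boundary is split into consecutive arcs $I_a,\Sigma_+,I_b,\Sigma_-$. A *crossing* is a path in $\mathcal R$ joining $I_a$ and $I_b$.
* Two disjoint segments $J_u,J_v$ across $\mathcal R$ from $\Sigma_+$ to $\Sigma_-$. They cut $\mathcal R$ into closed pieces: $\mathcal R_a$ between $I_a$ and $J_u$, then $\mathcal R_0$, then $\mathcal R_b$ between $J_v$ and $I_b$.
* Two connected finite unions of segments $\Gamma_a,\Gamma_b$.

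Put $\Gamma=\Gamma_a\cup\Gamma_b\cup J_u\cup J_v$. Given $w>0$, write $[F]$ for the closed $30w$-neighbourhood of $F$. The pattern *fits* $(a,b,u,v)$ if the following hold, together with the same conditions with $(a,u)$ and $(b,v)$ exchanged.

* **(F1)** $[\mathcal R]\subset B(0,R)$, $I_a\subset B(a,\rho R)$, $\Lambda\subset\operatorname{int}\mathcal R_0$ and $\mathcal R_0\subset B(0,10)$.
* **(F2)** $[J_u]\subset B(u,s)$ and $\mathcal R_a\cap\bar B(v,s)=\emptyset$.
* **(F3)** $\Gamma_a$ contains a polygon in $B(a,\rho R)\setminus[\mathcal R]$ surrounding $a$, and a polygon in $B(u,s)$ surrounding $u$. Also $[\Gamma_a]\subset\operatorname{int}\mathcal R\cup B(a,\rho R)$ and $[\Gamma_a]\cap\mathcal R_0\subset B(u,s)$.
* **(F4)** The three sets $[\Sigma_+]$, $[\Sigma_-]$ and $\Lambda\cup[\Gamma_a]\cup[\Gamma_b]$ are disjoint. Every continuum in $[J_u]$ that meets both $\Sigma_+$ and $\Sigma_-$ meets every crossing.

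Every quadruple is fitted by some pattern for all small $w$. Indeed, start with segments of length $s$ from $u$ and $v$, pointing directly away from each other. Continue them to $a$ and $b$ as disjoint simple polygonal arcs in the annular region $B(0,R)\setminus(\Lambda\cup\bar B(u,s)\cup\bar B(v,s))$. Let $\mathcal R$ be a convex polygon slightly larger than $\Lambda$, together with thin strips along the two arcs, stopped just before $a$ and $b$. Let $J_u,J_v$ cross the strips at distance $s/2$ from $u,v$. Let $\Gamma_a,\Gamma_b$ be the two arcs with tiny squares added around their endpoints.

Fitting is an open condition on the quadruple, and it persists when $w$ decreases. So there is a finite family $\mathcal G$ of patterns such that, for all small $w$, each quadruple is fitted by a member of $\mathcal G$.

### 5.3 The modification

Let $\sigma^0$ and $\hat\sigma$ be independent samples of $\mu$ on a fine lattice. For each pattern in $\mathcal G$, perform three steps.

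**Step 1: insertion.** Let $\sigma^1$ equal $\hat\sigma$ in $B(0,11)$ and $\sigma^0$ outside $B(0,20)$. Fill the annulus using the Gibbs conditional law. By Lemma 1, the law of $\sigma^1$ is at most $C\mu$.

**Step 2: short plus paths.** Let $H$ be the event that, for every $\zeta\in\mathcal A_w(\Gamma)$, there is a plus circuit around $A(\zeta;w,3w/2)$. Resample the spins in $B_{20w}(\Gamma)$ from their conditional law given the outside spins and $H$. By FKG and Strassen's theorem, this can be done so that the result satisfies $\sigma^2\ge\sigma^1$. By RSW and FKG, $H$ has conditional probability at least $c(w)>0$. Hence the law of $\sigma^2$ is at most $C(w)\mu$.

Circuits with $*$-adjacent centres intersect. So for each $F\in\{\Gamma_a,\Gamma_b,J_u,J_v\}$, the circuits indexed by $\mathcal A_w(F)$ form a plus continuum $\mathcal H(F)$. Each point of $F$ is surrounded by one of them. Therefore **every curve of diameter greater than $3w$ that meets $F$ also meets $\mathcal H(F)$.** By (1), distances within $[F]$ between points of $\mathcal H(F)$ are at most
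$$W=\sum_{\zeta\in w\mathbb Z^2\cap B_{4w}(\Gamma)}Y(\zeta,w).$$

For $\zeta$ in this sum, the law of $\sigma^2$ in $B(\zeta,5w)$ is at most $C\mu$ with $C$ *independent of $w$*. To see this, write $H=H'\cap H''$, where $H'$ involves the boundedly many annuli meeting $B(\zeta,10w)$ and $H''$ the rest. Let $\nu$ be $\mu$ conditioned on the spins outside $B_{20w}(\Gamma)$. For an event $E$ in $B(\zeta,5w)$, FKG and Lemma 1 give
$$\nu(E\mid H)\le\frac{\nu(E\cap H'')}{\nu(H')\nu(H'')}\le C\mu(E).$$

By (3) and (5), both the limit of the lattice variable $W$ and its analogue for $D$ in the limit configuration have expectation at most $C_{\mathcal G}w^{\theta-1}$. Since $\theta>1$, we can fix $w$ so that, for all small $r$, the following has probability at least $1-p'/6$.

* **(G6)** For every pattern in $\mathcal G$, both versions of $W$ are less than $\varepsilon$.

**Step 3: minus walls.** Treat the points $\zeta\in\mathcal A_w(\Sigma_+\cup\Sigma_-)$ one at a time. Let $\mathcal C_\zeta$ be the union of the minus $*$-clusters in $B(\zeta,2w)$ that meet $\bar B(\zeta,w)$. Let $E_\zeta$ be the event that $\mathcal C_\zeta$ contains a $*$-circuit around $A(\zeta;w,3w/2)$. It is decreasing, and it has probability at least $c$ given the spins outside $B(\zeta,2w)$.

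Resample $B(\zeta,2w)$ conditionally on $E_\zeta$, coupling the old and new spins as follows. Reveal sites one at a time, as long as an unrevealed site of $B(\zeta,2w)$ lies in $\bar B(\zeta,w)$ or is $*$-adjacent to a revealed site whose new spin is minus. By FKG and monotonicity, each pair of spins can be sampled with the new spin at most the old one. When the exploration stops, $E_\zeta$ is decided, and all revealed neighbours of unrevealed sites are plus in both configurations. The remaining conditional laws agree, so we take the remaining spins equal. Thus **spins change only on the new set $\mathcal C_\zeta$.**

Call the final configuration $\sigma^3$. Then $\sigma^3\le\sigma^2$, and the law of $\sigma^3$ is at most $C\mu$.

Let the *obstacle* $O_\zeta\subset B(\zeta,2w)$ be $\bar B(\zeta,w)$ together with the new set $\mathcal C_\zeta$, drawn with its $*$-edges. It is connected and meets $\Sigma_+$ or $\Sigma_-$. The obstacles cover $\Sigma_\pm$ and contain every site changed in Step 3. No plus path of $\sigma^3$ with diameter greater than $3w$ meets an obstacle.

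Passing to a joint subsequential limit gives $\omega^0,\hat\omega$ and, for each pattern, $\omega^1,\omega^2,\omega^3$. We use matching superscripts for $\Upsilon$, $D$ and $d$. The configurations $\omega^0$ and $\hat\omega$ are independent with law $\mathbf P$, and
$$\operatorname{Law}(\omega^3)\le C\,\mathbf P.\tag{8}$$
Call $z$ *good* if (G1)–(G6) hold. This has probability at least $1-p'$.

### 5.4 The modified geodesic uses the shortcut

Fix disjoint closed discs $V_1,V_2$. Call $z$ *useful* for a configuration if $D(V_1,V_2)<\infty$ and every $D$-geodesic from $V_1$ to $V_2$ has a subarc in $B(0,R)$ whose endpoints satisfy
$$M_+D(x,y)-d(x,y)\ge g.$$

**Lemma 11.** *Suppose that $V_1,V_2$ lie outside $B(0,3R)$ and that a geodesic $P$ from $V_1$ to $V_2$ in $\Upsilon^0$ meets $B(0,R/2)$. Suppose also that $z$ is good and that $\hat\omega$ has a shortcut at $(z,r)$. Then $z$ is useful for $\omega^3$ for some pattern in $\mathcal G$.*

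*Proof.* Let $(K,t),u,v$ be the shortcut, and put $\ell=\hat D(u,v;B(0,10))$. Then $\ell\ge h$ and $t\le M\ell$. Let $a,b$ be the first and last points of $P$ in $\bar B(0,R)$. By (G1), $D^0(a,b)\ge hR^\theta$, so $|a-b|\ge\eta R$ by (G4). Choose a pattern fitting $(a,b,u,v)$. All comparisons of $D$-lengths between configurations below use Lemma 2.

*(i) The distance drops.* The parts of $P$ before $a$ and after $b$ avoid $\bar B(0,20)$ and $[\Sigma_\pm]$. They therefore lie in $\Upsilon^3$, with no larger length. By (F3), they meet $\mathcal H(\Gamma_a)$ and $\mathcal H(\Gamma_b)$ respectively, and hence meet subsequential limits of these sets. The path from $u$ to $v$ given by (G3) lies in $\Lambda$ and meets both limits. Step 3 changes nothing near $\Lambda\cup[\Gamma_a]\cup[\Gamma_b]$. By (G6) and (7),
$$D^3(V_1,V_2)\le D^0(V_1,V_2)-hR^\theta+\ell_0+2\varepsilon<D^0(V_1,V_2)-hR^\theta/2.\tag{9}$$

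*(ii) Every new geodesic crosses $\mathcal R$.* Let $P^3$ be a geodesic from $V_1$ to $V_2$ in $\Upsilon^3$. Let $\gamma_k$ be plus paths of $\sigma^3_k$ converging uniformly to it. We claim that $\gamma_k$ contains a crossing for all large $k$.

Suppose this fails along a subsequence. Since $\gamma_k$ avoids $\Sigma_\pm$, each of its excursions into $\operatorname{int}\mathcal R$ starts and finishes on the same end, $I_a$ or $I_b$. Delete the portion from its first visit to an end until its last visit to that end. Do the same for the other end with what remains. In the limit we obtain at most three subarcs of $P^3$ that avoid $\operatorname{int}\mathcal R$ and lead from $V_1$ to $V_2$, with jumps inside $I_a$ or $I_b$.

Now perform the same deletions for the three closed discs of radius $\rho R$ about $a$, $b$ and $0$. At most four arcs remain, and they avoid the open discs. Each joins two different sets among $V_1,V_2$ and the three discs, so it has diameter at least $\varepsilon_1R$.

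New plus spins were created only in $\bar B(0,20)\cup[\Gamma]$. This compact set lies in the union of $\operatorname{int}\mathcal R$ and the three open discs. So the remaining arcs lie in $\Upsilon^0$, with no larger length. By (G5), each jump can be bridged in $\Upsilon^0$ at cost at most $hR^\theta/10$. Thus $D^0(V_1,V_2)\le D^3(V_1,V_2)+3hR^\theta/10$, contradicting (9).

*(iii) A short lattice route.* By (G6), $\sigma^2_k$ has a simple plus path in $[J_u]$ from $\Sigma_+$ to $\Sigma_-$ of length at most $\varepsilon$. Let $\pi_u$ be its subarc from its last visit to an obstacle on $\Sigma_+$ until its next visit to an obstacle on $\Sigma_-$. The path supplied by (1) stays within $8w$ of $J_u$. So $\pi_u$ and these two obstacles form a continuum in $[J_u]$ meeting both $\Sigma_\pm$.

By (F4), every plus crossing in $\sigma^3_k$ meets this continuum, and hence meets $\pi_u$. No interior vertex of $\pi_u$ changes in Step 3. Therefore any two points of $\pi_u\cap\Upsilon(\sigma^3_k)$ are at chemical distance at most $\varepsilon$ in $\sigma^3_k$. Define $\pi_v$ in the same way.

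The lattice continua approximating $K$ have length at most $t+o(1)$. They eventually lie in $\Lambda$ and meet both $\mathcal H(\Gamma_a)$ and $\mathcal H(\Gamma_b)$. Start at a point of $\mathcal H(\Gamma_a)$ outside $\mathcal R$, and travel within $[\Gamma_a]$ to the approximating continuum. Follow it to $\mathcal H(\Gamma_b)$, and leave $\mathcal R$ within $[\Gamma_b]$. By (F3) and (F4), this route is plus in $\sigma^3_k$ and contains a crossing. Its length is at most $t+2\varepsilon+o(1)$.

This crossing and the crossing in $\gamma_k$ both meet $\pi_u$ and $\pi_v$. Passing to the limit, we find a subarc of $P^3$ in $\mathcal R$, with endpoints $x\in B(u,s)$ and $y\in B(v,s)$, such that
$$d^3(x,y)\le t+4\varepsilon\le M\ell+4\varepsilon .$$

*(iv) A lower bound on $D^3(x,y)$.* This subarc contains an arc from $\partial B(u,s)$ to $\partial B(v,s)$ that avoids the two open discs. By (F2) that arc lies in $\mathcal R_0$, and by (F2) and (F3) it avoids $[\Gamma]$. In a neighbourhood of it we have $\Upsilon^3\subset\hat\Upsilon$. By (G2), its endpoints can be joined to $u$ and $v$ in $\hat\Upsilon\cap B(0,10)$ at cost $\varepsilon$ each. Since $P^3$ is a geodesic, $D^3(x,y)\ge\ell-2\varepsilon$. Therefore
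$$M_+D^3(x,y)-d^3(x,y)\ge(M_+-M)h-(2M_++4)\varepsilon\ge g .\qquad∎$$

### 5.5 Proof of Theorem 9

Return to the original units. Write
$$\mathsf D=D(V_1,V_2),\qquad\mathsf d=d(V_1,V_2),\qquad\Delta=M_+\mathsf D-\mathsf d\quad\text{on }\{\mathsf D<\infty\}.$$
Let $z$ range over the grid $(Rr/2)\mathbb Z^2$. This grid splits into $16$ classes, within each of which the discs $B(z,Rr)$ are disjoint. Adding the gains along one geodesic gives, $\mathbf P$-almost surely on $\{\mathsf D<\infty\}$,
$$gr^\theta\,\#\{z\text{ useful}\}\le16\Delta .\tag{10}$$

For $\tau\in(0,M_+)$, $T<\infty$ and $\xi\ge0$, consider the event
$$\mathcal E_\xi=\{\mathsf D\le T,\ \ \mathsf d\ge(M_+-\tau)\mathsf D-\xi\}.$$
We will show that $\mathbf P(\mathcal E_0)=0$ for some $\tau$ independent of $V_1,V_2,T$.

Starting from the same $\sigma^0$, perform the modification separately at each $z$. Use independent auxiliary randomness, including independent copies $\hat\sigma$, at different $z$. Take a joint limit. For $G\in\mathcal G$, write $\omega^{z,G}$ for the resulting $\omega^3$. Each $\omega^{z,G}$ is modified near one point only.

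On $\{\mathsf D<\infty\}$, choose a geodesic measurably in $\omega^0$. Let $P'$ be its middle half, and put $\mathcal A=\mathcal A_{Rr/2}(P')$. The arc $P'$ is at positive distance from $V_1\cup V_2$. Each of the following statements fails with probability tending to $0$ as $r\to0$ along the sequence of Lemma 10.

1. *$|\mathcal A|\ge cr^{-\theta}\mathsf D$.* This is (2).

2. *At least $p|\mathcal A|/2$ points $z\in\mathcal A$ have a shortcut in their copy $\hat\omega$.* These copies are independent of each other and of $\omega^0$.

3. *At most $p|\mathcal A|/4$ points of $\mathcal A$ are not good.* Goodness is determined by the restrictions to $B(z,5Rr)$ of the configurations built at $z$, together with the limits of the variables $W$. On the lattice, these data depend only on $\sigma^0$ near that disc and on the auxiliary randomness at $z$. The product bound from (M) passes to the limit, so Lemma 3 applies at scale $Rr/2$.

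4. *For fixed $\xi>0$, we have $\mathsf d(\omega^{z,G})\ge\mathsf d(\omega^0)-\xi$ for all $z\in\mathcal A$ and all $G$.* Take lattice paths in the modified configuration whose endpoints approach $V_1$ and $V_2$. If they avoid $B(z,2Rr)$, they are paths of $\sigma^0$. Otherwise their parts before the first and after the last visit to this disc are paths of $\sigma^0$, with diameters bounded below independently of $r$. The two limiting cut points are within $4Rr$ of each other. For small $r$ they lie in the same carpet of $\Upsilon^0$, at $d^0$-distance at most $\xi$, by local finiteness and Lemma 8.

Suppose these statements hold and $\omega^0\in\mathcal E_0$. Then Lemma 11 applies at $c_1r^{-\theta}\mathsf D$ or more points $z$. For each of them and the corresponding $G$, the point $z$ is useful for $\omega^{z,G}$. Moreover $\omega^{z,G}\in\mathcal E_\xi$, by (9) and statement 4. Using (8) and then (10), we obtain
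$$\begin{aligned}
c_1\mathbf E[\mathsf D;\mathcal E_0]-o(1)
&\le r^\theta\sum_{z}\sum_{G\in\mathcal G}\mathbb P\big(\omega^{z,G}\in\mathcal E_\xi,\ z\text{ is useful for }\omega^{z,G}\big)\\
&\le C|\mathcal G|\,r^\theta\,\mathbf E\big[\#\{z\text{ useful}\};\mathcal E_\xi\big]\\
&\le C_2\,\mathbf E[\Delta;\mathcal E_\xi]\ \le\ C_2\tau\,\mathbf E[\mathsf D;\mathcal E_\xi]+C_2\xi .
\end{aligned}$$
The constants $c_1,C_2$ do not depend on $V_1,V_2,T,\tau,\xi$. Let $r\to0$ and then $\xi\to0$. If $\tau<c_1/C_2$, we get $\mathbf E[\mathsf D;\mathcal E_0]=0$, and so $\mathbf P(\mathcal E_0)=0$.

Thus, almost surely, $d(V_1,V_2)\le(M_+-\tau)D(V_1,V_2)$ for all disjoint rational discs. Shrink the discs to two distinct points of a carpet. Eventually this is the only carpet meeting both discs. By continuity, $d\le(M_+-\tau)D$ on every carpet. This contradicts the optimality of $M_+$. ∎

## 6. Proofs of the main theorems

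**Convergence of crossing lengths.** Take a subsequential limit as in Section 4, so that $d=cD$. For each carpet, the local extreme values of $x\mapsto|x|$ on it form a countable set. By scale invariance, a fixed radius is almost surely not such a value. So points of a carpet on $\partial B(0,\lambda)$ or $\partial B(0,2\lambda)$ can be approximated within that carpet from both sides of the circle.

Together with (C1) and Lemma 8, this shows the following for bounded centres $z_k$, in lattice units. Almost surely, $S(z_k,\lambda n_k)$ is eventually finite if $S^D_\lambda<\infty$, and eventually infinite otherwise. In the first case,
$$S(z_k,\lambda n_k)/\mathfrak b_{n_k}\to c\,S^D_\lambda .\tag{11}$$
By the choice of $p_0$, it follows that
$$c=0\ \Rightarrow\ q(n_k)/\mathfrak b_{n_k}\to0,\qquad c>0\ \Rightarrow\ \liminf_k q(n_k)/\mathfrak b_{n_k}>0.\tag{12}$$

**Nondegeneracy.** We claim that $\sup_nQ(n)/q(n)<\infty$. If not, choose $n_k\to\infty$ such that
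$$Q(n_k)>\mathfrak b_{n_k}/2,\qquad\mathfrak b_{n_k}/q(n_k)\to\infty,$$
and pass to a limit. By (12), $c=0$.

In rescaled units, there are centres $z_k\to0$ with $\mathbb EL_k(z_k,1)\ge1/2$. Let $F_k$ be the event that there is a minus circuit around $A(z_k;3,7/2)$. Given the spins in $B(z_k,5/2)$, both $F_k$ and $\{L_k(z_k,1)>\varepsilon\}$ are decreasing events. By FKG and RSW,
$$\mathbb P(L_k(z_k,1)>\varepsilon)\le C\,\mathbb P(L_k(z_k,1)>\varepsilon,\ F_k).$$
On $F_k$, the internal distances defining $L_k(z_k,1)$ equal the unrestricted distances. These tend to $0$ uniformly, by Lemma 8 for large clusters and by (6) for small ones. So $L_k(z_k,1)\to0$ in probability. By (4) it also tends to $0$ in mean, a contradiction.

Hence $\mathfrak b_n\le Cq(n)$ for all $n$. By (12), **every subsequential limit has $c>0$.**

**Theorems A and B.** By (1) and (4), the variables $S(0,\lambda n)\mathbf 1_{\{S(0,\lambda n)<\infty\}}/\mathfrak b_n$ have bounded moments of every order. So (11) and the normalization of $D$ give $\mathfrak a_{n_k}/\mathfrak b_{n_k}\to c$. With the normalization $\mathfrak a_n$, every subsequential limit is therefore exactly $D$. This proves the first assertion of Theorem B. Taking means and using (D2) gives $\mathfrak a_{\lambda n}/\mathfrak a_n\to\lambda^\theta$. Regular variation then gives $\mathfrak a_n=n^{\theta+o(1)}$.

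Lemma 8 gives convergence in law of the graphs in Theorem A, jointly with the loops. For a prescribed coupling, append its CLE and the graph of $D$ on $X$ to the variables in §2.4. In any joint limit, the appended CLE equals the limit of the lattice loops. Since $D$ is a function of the CLE, the two limiting graphs coincide. So their Hausdorff distance tends to $0$ in probability. ∎

**Theorem C.** Restrict the configuration in the domain to a compact subset, and extend it to the plane using the conditional law of $\mu$. By Lemma 1, the extension has law at most $C\mu$. Its subsequential limits are thus absolutely continuous with respect to those above, and they satisfy $d=D$ in the normalization $\mathfrak a_n$. With minus boundary conditions, every plus carpet is compactly contained in the domain. Exhausting the domain proves convergence. It also shows that (D1) and (D2) hold for these carpets.

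By conformal invariance of CLE, $\varphi(X)$ is a carpet of a CLE$_3$ in the image domain. Fix $x_0\in X$ and rationals $0<\lambda_1<|\varphi'(x_0)|<\lambda_2$. For paths $P$ near $x_0$ and small $\varepsilon$, we have $B_\varepsilon(\varphi(P))\subset\varphi(B_{\varepsilon/\lambda_1}(P))$. Therefore
$$\operatorname{Leb}B_\varepsilon(\varphi(P))\le(\lambda_2/\lambda_1)^2\operatorname{Leb}B_\varepsilon(\lambda_1P).$$
For $x,y$ close to $x_0$, near-minimizers in (D1) for $\lambda_1X$ stay close to $\lambda_1x_0$, as in Lemma 2. Hence
$$D_{\varphi(X)}(\varphi(x),\varphi(y))\le(\lambda_2/\lambda_1)^2\lambda_1^\theta\,D_X(x,y).$$
The same argument applies to $\varphi^{-1}$. So $D_{\varphi(X)}(\varphi(x),\varphi(y))/D_X(x,y)\to|\varphi'(x_0)|^\theta$ as distinct points $x,y$ tend to $x_0$. Summing over fine partitions of a path gives the formula. ∎
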